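\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand\R{{\mathbb R}}
\newcommand\tO{\widetilde O}
\DeclareMathOperator{\cv}{cv}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rmq}{Remark}[section]

\begin{document}

\title[A smooth convex domain without dispersion]{Complete failure of dispersion and of sharp Strichartz estimates for the wave equation in a smooth convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\geq2$ we construct a smooth bounded convex domain of $\R^d$, positively curved at all boundary points but one, in which the wave equation has no dispersion, not even in the tangential directions: a full cone of rays issued from a point refocuses exactly, at arbitrarily small times. In the same domain every sharp admissible Strichartz estimate other than the energy estimate fails, by more than any prescribed factor $h^{-o(1)}$. For $d\geq 3$, earlier counterexamples required $r>4$ and $d\leq4$. We also show that, for $d\ge3$, the $1/4$ loss of strictly convex domains is exceeded in convex domains of finite type, such as the unit ball of the $\ell^4$ norm.
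\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^d$, $d\geq2$, be a smooth bounded domain, and let $u$ solve
\begin{equation}\label{WE}
\left\{\begin{array}{l}(\partial_t^2-\Delta)u=0\ \text{ in }\Omega,\\
u|_{t=0}=u_0,\quad\partial_tu|_{t=0}=u_1,\\ u|_{\partial\Omega}=0.\end{array}\right.
\end{equation}
Fix $\chi\in C_0^\infty((0,\infty))$ equal to $1$ near $1$. Solutions of frequency $1/h$ are described by the propagator $U_h(t)=\chi(h\sqrt{-\Delta})e^{-it\sqrt{-\Delta}}$, where $\Delta$ is the Dirichlet Laplacian. Their spreading is measured in two ways. \emph{Dispersion of order $\alpha$} means that, for some $t_0>0$,
\begin{equation}\label{disp}
\|U_h(t)\|_{L^1\to L^\infty}\leq Ch^{-d}\min\{1,(h/t)^{\alpha}\},\qquad 0<t\leq t_0,\quad 0<h<1.
\end{equation}
The case $\alpha=0$ is Sobolev embedding and always holds. The \emph{Strichartz estimate} for a pair $(q,r)$ says that
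\begin{equation}\label{stri}
S_{q,r}(h,t_0)=h^{\beta}\|U_h\|_{L^2(\Omega)\to L^q([0,t_0],L^r(\Omega))},\qquad\beta=d\Big(\frac12-\frac1r\Big)-\frac1q,
\end{equation}
stays bounded as $h\to0$. A pair with $q,r\ge2$ is \emph{sharp admissible} if
\begin{equation}\label{adm}
\frac1q=\frac{d-1}2\Big(\frac12-\frac1r\Big).
\end{equation}
Bounds of this kind are basic to two subjects:
\begin{itemize}
\item the Cauchy theory of nonlinear waves in domains, as in \cite{BLP};
\item $L^r$ bounds for spectral clusters, as in \cite{SS07}.
\end{itemize}

On $\R^d$ and on closed manifolds, \eqref{disp} holds with $\alpha=(d-1)/2$, and the sharp admissible estimates follow, except for $(d,q,r)=(3,2,\infty)$ \cite{St,MSS,KT}. Outside a strictly convex obstacle the non-endpoint Strichartz estimates remain true \cite{SS95}.

Inside a strictly convex domain, caustics form in arbitrarily small time. Ivanovici, Lebeau and Planchon \cite{ILP1} proved that the optimal order of dispersion in the Friedlander model is
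\begin{equation}\label{quarter}
\alpha=\frac{d-2}2+\frac14 .
\end{equation}
With Lascar \cite{ILLP} they extended this to all boundaries with positive definite second fundamental form; see \cite{IS} for the Neumann condition and \cite{Me} for a cylindrical model. In \eqref{quarter}, the $d-2$ tangential directions orthogonal to the ray disperse as in free space, and only the normal direction suffers a loss. For a general smooth domain, Strichartz estimates are known for a range of non-sharp pairs \cite{BSS}. That range deteriorates with the dimension, and in \cite{ILP1} this is attributed to the method, which does not detect the expected tangential dispersion. To our knowledge it was not known whether \eqref{disp} holds with some $\alpha>0$ in every smooth domain of dimension $d\geq3$, or in every convex one.

On the negative side, Ivanovici \cite{I1,I2} showed that sharp admissible estimates with $r>4$ fail, by a power of $h$, in every smooth bounded domain, and asked for the true range in all dimensions. Such pairs exist only if $d\leq4$. In \cite{ILP2} the restriction $r>4$ was removed for the two-dimensional model (see \cite{ILP3} for positive results), but for $d\geq3$ that construction gives back the exponents of \cite{I2}. Thus no counterexample was available for $d\geq5$, nor for Strichartz's original $L^4$ inequality in dimension three.

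We show that, in a general smooth convex domain, no dispersion survives and no sharp admissible estimate with $q<\infty$ does.

\begin{thm}\label{T1}
Let $d\geq2$. There is a bounded convex domain $\Omega\subset\R^d$ with $C^\infty$ boundary, whose second fundamental form is positive definite except at one point, and there are positive times $t_n\to0$, such that
\[
\liminf_{h\to0}\,h^d\,\|U_h(t_n)\|_{L^1\to L^\infty}>0\qquad\text{for every }n.
\]
In particular \eqref{disp} is false for every $\alpha>0$ and every $t_0>0$.
\end{thm}

\begin{thm}\label{T2}
Let $\omega(h)\geq1$ be any function with $\log\omega(h)=o(\log\frac1h)$. The domain in Theorem \ref{T1} can be chosen so that, for every sharp admissible pair with $q<\infty$ and every $t_0>0$,
\[
\lim_{h\to0}\frac{S_{q,r}(h,t_0)}{\omega(h)}=+\infty .
\]
\end{thm}

\begin{rmq}
The loss in Theorem \ref{T2} is not a power of $h$, and the theorem says nothing about non-sharp pairs. For $r>4$ the loss in \cite{I2} is larger. The new range is $2<r\leq4$, which contains all the pairs of the theorem when $d\geq5$.
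\end{rmq}

\begin{rmq}
Let $d=3$ and $\mathcal H=D((-\Delta)^{1/4})\times D((-\Delta)^{-1/4})$. If $u$ is a real solution of \eqref{WE} with bounded spectrum, and $(\partial_t^2-\Delta)w=u^3$ with zero initial and boundary data, then $\int_0^{t_0}\!\int u^4=\int(u\,\partial_tw-w\,\partial_tu)|_{t=t_0}$. By Theorem \ref{T2} with $q=r=4$, the first Picard iterate of the cubic wave equation is therefore unbounded on the unit ball of $\mathcal H$. In $\R^3$, Picard iteration solves that equation for all small data in this space.
\end{rmq}

The exceptional point in Theorem \ref{T1} is infinitely flat. In the normal direction, a finite order degeneracy is enough to break \eqref{quarter}.

\begin{thm}\label{T3}
Let $d\geq3$.
\begin{enumerate}
\item[(a)] In $\{X_1^4+\dots+X_d^4<1\}$, estimate \eqref{disp} forces $\alpha\leq\frac{d-2}2+\frac16$.
\item[(b)] For each integer $k\geq2$ there is a smooth bounded convex domain, whose tangent lines all have order of contact at most $2k$, in which \eqref{disp} forces $\alpha\leq\frac{d-2}2+\frac1{2k+2}$.
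\end{enumerate}
\end{thm}

The main step is to build a \emph{perfect lens} out of an arbitrarily short piece of convex boundary which is arbitrarily flat in $C^k$. For $d=2$ an arc of a thin ellipse does this. For $d\geq3$, such a boundary hardly deflects a nearly glancing ray in the $d-2$ remaining directions, and these deflections cannot add up to a focus. We use instability instead. A string of cylindrical mirrors along a hyperbolic trajectory expands the normal direction exponentially. We feed it a wave front very close to the stable one, with a tiny coupling to one tangential frequency. The rays that stay near the trajectory then come out with a tangential phase changed by a square, whose size does not depend on the coupling. After $d-2$ strings, a diverging spherical wave has become a converging one. Placing $K$ such devices in a row makes a Knapp packet refocus $K$ times, which multiplies its Strichartz norm by $K^{1/q}$.

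Several ingredients have a history. Defining a mirror by equating two eikonals goes back to Levi-Civita \cite{LC}; see \cite{PTT,Gl} for what systems of mirrors can realize when no flatness is required. Long hyperbolic passages are used to amplify small perturbations in \cite{GTS} and, for planar billiards, in \cite{Ca}. Packets that stay focused for too long underlie the counterexamples for rough metrics in \cite{ST}, and counting successive peaks is the strategy of \cite{I1,ILP2}. Our approximate solutions are Gaussian beams \cite{Ra}.

Section \ref{S2} is purely geometric and constructs the domain. Section \ref{S3} proves the three theorems, and two elementary lemmas are proved in the Appendix. Points of $\R^d$ are written $X=(x,y,z)$ with $z\in\R^m$, $m=d-2$, and we set $p=(x,y)$, $Y=(y,z)$. For $d=2$ the variable $z$ is absent. We write $A\lesssim B$ for $A\leq CB$; what $C$ may depend on is specified as we go.

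\section{The billiard flow: lenses and construction of the domain}\label{S2}

\subsection{Digression on jets}\label{jets}
Until Section \ref{domain} we fix an integer $k\geq3$. Constants depend only on $d$ and $k$, the parameter $\theta>0$ is small in terms of $d$ and $k$, and $\Lambda=\log(1/\theta)$. A smooth germ at the origin is $\tO(\epsilon)$ if all its derivatives of order at most $k$, \emph{at the origin}, are bounded by $\Lambda^C\epsilon$. Nothing is required of the size of its domain.

If $v\mapsto\Phi(v,0)$ has a nondegenerate critical point at $0$, then $\cv_v\Phi$ denotes the critical value, as a germ in the other variables. The $k$-jet of a composition, of an implicit function or of a critical value is a polynomial in the $k$-jets of the data and in the inverse of the relevant determinant. This gives the following \emph{stability} property. Suppose the data and that inverse are $\tO(1)$, and add to the data a term $\tO(\epsilon)$, $\epsilon\leq\theta$, which vanishes at the origin together with its differential. Then the result changes by $\tO(\epsilon)$.

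\subsection{Rescaled variables}
In the plane $z=0$, let $\gamma$ be a unit speed billiard trajectory in a disk of radius $1/(2\theta)$, with chords of length $1$. The sine of its angle with the circle is $\theta$. Its vertices are $V_j=\gamma(j-\frac12)$, and the midpoints of its chords are $O_j=\gamma(j)$. Let $n_j$ be the unit normal to the chord at $O_j$ pointing to the center, and set $O_j(s)=O_j+\theta sn_j$.

The \emph{frame at $V_j$} has origin $V_j$, with $x$ along the inner normal of the circle and $y$ along its oriented tangent. In this frame we write $x=\theta\xi$. With $\theta'=\sqrt{1-\theta^2}$, we have $O_{j-1}(s)=(\theta(\frac12+\theta's),-\frac{\theta'}2+\theta^2s)$, and $O_j(s)$ is the image of this point under $y\mapsto-y$. Hence, for $p=(\theta\xi,y)$,
\begin{equation}\label{dist}
|p-O_{j-1}(s)|=\tfrac12+y+\theta^2L(s,\xi,y),\qquad|p-O_j(s)|=\tfrac12-y+\theta^2L(s,\xi,-y),
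\end{equation}
where $L$ is holomorphic in $(s,\xi,y,\theta^2)$ near $0$, and
\begin{equation}\label{L}
L|_{\theta=0}=\frac{(\frac12+s-\xi)^2}{1+2y}-\frac14-s=-\xi-\frac y2+(s-\xi-y)^2+\cdots .
\end{equation}
Dots stand for terms of order at least three.

Put at $V_j$ the planar mirror $\xi=2y^2$, which is twice as curved as the circle. The reflected ray from $O_{j-1}(s)$ to $O_j(s')$ has length $1+\theta^2G(s,s')$, where
\[
G(s,s')=\cv_y\big(L(s,2y^2,y)+L(s',2y^2,-y)\big).
\]
For $\theta=0$ the function in parentheses is $s^2+s'^2-2y^2-2y(s-s')+\cdots$. Thus $G$ is holomorphic in $(s,s',\theta^2)$ and symmetric, $G(0)=0$, $dG(0)=0$, and
\begin{equation}\label{G}
G|_{\theta=0}=\tfrac32(s^2+s'^2)-ss'+\cdots .
\end{equation}
Along a string of such mirrors $\gamma$ is hyperbolic, and the two ends of the string decouple. The next lemma is proved in the Appendix.

\begin{lemma}\label{string}
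Put the mirror $\xi=2y^2$ at $V_{j+1},\dots,V_{j+N}$, with $N\geq2$. For small $s,s'$ there is a unique planar ray close to $\gamma$ from $O_j(s)$ to $O_{j+N}(s')$. Its length is
\[
\mathcal L(s,s')=N+\theta^2\big(b(s)+b(s')+\epsilon(s,s')\big).
\]
The functions $b$ and $\epsilon$ are holomorphic in neighborhoods of $0$ independent of $N$ and $\theta$, where $|b|\leq C$ and $|\epsilon|\leq C2^{-N}|ss'|$. Moreover $b(0)=b'(0)=0$, $2\leq b''(0)\leq4$ and $\partial_s\partial_{s'}\mathcal L(0)\neq0$.
\end{lemma}

\subsection{A perfect lens}
A germ of hypersurface of $\R^d$ at $V_j$ is a \emph{tame mirror} if, in the frame at $V_j$, it is given by
\[
\xi=F(y)+\delta\,a(y,z),\qquad0<\delta\leq\theta,
\]
where $F$ and $a$ are $\tO(1)$, vanish at $0$ together with their differentials, and satisfy
\[
\tfrac12\leq F''(0)\leq4,\qquad\nabla_z^2a(0)\geq\Lambda^{-3}.
\]

\begin{prop}\label{lens}
There are an integer $1\le T\leq C\Lambda$ and tame mirrors at $V_1,\dots,V_T$ such that every ray leaving $O_0$ in a direction close enough to $\dot\gamma(0)$ is at $O_T$ at time $T$.
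\end{prop}

\begin{proof}
Set $N=\lceil(4k+4)\log_2(1/\theta)\rceil$, $j_i=1+i(N+1)$ for $0\leq i\leq m$, and $T=j_m$. We call $V_{j_0},\dots,V_{j_m}$ the \emph{junctions}. At the other vertices we put, for now, the cylinder $\xi=2y^2$. For $1\le i\le m$, the $i$-th string consists of the $N$ cylinders between $O_{j_{i-1}}$ and $O_{j_i-1}$. We shall prescribe the rays in each string and deduce the mirrors at the junctions.

\smallskip\noindent\emph{Step 1: families of lines.}
Let $\rho(\zeta)=\sqrt{1-|\zeta|^2}$ for $\zeta\in\R^m$. Let $W(s,\zeta)$ be a germ with $W(0)=j$ and $dW(0)=0$. Let $\nu(s,\zeta)$ be the planar unit vector near $\dot\gamma(j)$ with $\theta\,\nu\cdot n_j=\partial_sW$. We denote by $\mathcal F_j(W)$ the family of lines
\[
\text{through }\big(O_j(s),-\nabla_\zeta(\rho W)\big)\quad\text{with direction }(\rho\nu,\zeta).
\]
A cylinder preserves $\zeta$ and acts on the planar projection of a ray by planar reflection. When that projection advances by a length $l$, the coordinate $z$ increases by $l\zeta/\rho=-l\nabla\rho$. The first variation formula therefore gives two facts, provided the critical points involved are nondegenerate.

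First, a string of $N$ cylinders carries $\mathcal F_j(W)$ onto $\mathcal F_{j+N}(W')$, where
\begin{equation}\label{prop}
W'(s',\zeta)=\cv_s\big(W(s,\zeta)+\mathcal L(s,s')\big).
\end{equation}
Indeed, $s$ is critical exactly when the planar ray from $O_j(s)$ to $O_{j+N}(s')$ starts in the direction $\nu$. In that case $\partial_{s'}W'=\partial_{s'}\mathcal L$ and $\nabla_\zeta(\rho W')=\nabla_\zeta(\rho W)+\mathcal L\nabla\rho$. The map $(s',\zeta)\mapsto(s,\zeta)$ is a local diffeomorphism because $\partial_s\partial_{s'}\mathcal L(0)\neq0$.

Second, define, with the sign $+$ near $V_{j+1}$ and the sign $-$ near $V_j$,
\begin{equation}\label{eik}
w(p,\zeta)=\cv_s\big(W(s,\zeta)\pm|p-O_j(s)|\big),\qquad\phi(p,z)=\cv_\zeta\big(\rho(\zeta)w(p,\zeta)+z\cdot\zeta\big).
\end{equation}
Then $\nabla\phi=(\rho\nabla_pw,\zeta)$ is a unit vector field, and its integral lines are the lines of $\mathcal F_j(W)$. We call $\phi$ the eikonal of the family.

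\smallskip\noindent\emph{Step 2: the rays in each string.}
Set $e_i=\zeta_i^2/(\rho(1+\rho))$ and $e=e_1+\dots+e_m$, so that $\rho e=1-\rho$. With $T'=T+(m+1)\theta^3$, define for $0\leq i\leq m$
\[
E_i^-=T'(e_1+\dots+e_i)-i\theta^3e,\qquad E_i^+=E_i^--\theta^3e .
\]
Then
\[
E_0^-=0,\qquad E_m^+=Te,\qquad E_i^--E_{i-1}^+=B_i^2\quad\text{with}\quad B_i=\zeta_i\Big(\frac{T'}{\rho(1+\rho)}\Big)^{1/2}.
\]
All these germs are smooth and $\tO(1)$. Into the $i$-th string we send $\mathcal F_{j_{i-1}}(W_i)$, where
\begin{equation}\label{key}
W_i(s,\zeta)=j_{i-1}-\theta^2b(s)+E_i^-(\zeta)-\big(B_i(\zeta)-\theta^4s\big)^2 .
\end{equation}
Expanding the square,
\begin{equation}\label{entry}
W_i=j_{i-1}-\theta^2b(s)+E_{i-1}^+(\zeta)+\tO(\theta^4).
\end{equation}
In \eqref{prop} the two terms $\theta^2b(s)$ cancel. With $v=\theta^4s$ we get
\[
W_i'=j_i-1+\theta^2b(s')+E_i^-(\zeta)+\cv_v\big(-(B_i(\zeta)-v)^2+\theta^2\epsilon(\theta^{-4}v,s')\big).
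\]
By Cauchy's inequalities and the choice of $N$, the germ $\epsilon(\theta^{-4}v,s')$ is $\tO(\theta^4)$. Without it the critical value would be zero. By stability,
\begin{equation}\label{exit}
W_i'=j_i-1+\theta^2b(s')+E_i^-(\zeta)+\tO(\theta^4).
\end{equation}
So the string has turned $E_{i-1}^+$ into $E_i^-=E_{i-1}^++B_i^2$.

\smallskip\noindent\emph{Step 3: the junctions.}
Fix $0\leq i\leq m$, work in the frame at $V_{j_i}$, and set $\sigma=j_i-\frac12$. The incoming germs $w^-,\phi^-$ are obtained from $W_i'$ by \eqref{eik}, and the outgoing germs $w^+,\phi^+$ from $W_{i+1}$. At the two ends we take instead
\[
w^-=|p-O_0|\quad(i=0),\qquad w^+=T-|p-O_T|+Te\quad(i=m),
\]
and define $\phi^\pm$ by the second formula in \eqref{eik}. Since $\rho e=1-\rho$, this gives
\begin{equation}\label{ends}
\phi^-=|X-O_0|\quad(i=0),\qquad\phi^+=T-|X-O_T|\quad(i=m).
\end{equation}
In every case \eqref{dist}, \eqref{entry}, \eqref{exit} and stability (applied after dividing the terms that contain $s$ by $\theta^2$) yield
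\[
w^\pm=\sigma+y+\theta^2A^\pm(\xi,y)+E_i^\pm(\zeta)+\tO(\theta^4)
\]
in the variables $(\xi,y,\zeta)$. Here each of $A^-(\xi,y)$ and $-A^+(\xi,-y)$ is either $L(0,\xi,y)$ or $\cv_s(b(s)+L(s,\xi,y))$. By \eqref{L}, up to errors $O(\theta^2)$ in the coefficients, these two germs are $-\xi-\frac y2+c(\xi+y)^2+\cdots$, with $c=1$ and $c=b''(0)/(b''(0)+2)$ respectively. In both cases $\frac12\le c\le1$. At the origin, $A^+-A^-$ vanishes and its differential is exactly $2d\xi$, because $\nabla_pw^\pm=(\pm\theta,\theta')$ there. Thus $\{A^+=A^-\}$ is a curve $\xi=F(y)$ with $F=\tO(1)$, $F(0)=F'(0)=0$ and $\frac12\leq F''(0)\leq4$.

Now consider
\[
\Theta(\tau,z)=\cv_\zeta\big(\rho(\zeta)(\sigma+\tau+E_i^-(\zeta))+z\cdot\zeta\big).
\]
The Hessian $H$ in $\zeta$ at the origin is diagonal, with entries $T-\sigma+O(\theta^3)$ or $-\sigma+O(\theta^3)$. Their moduli lie in $[\frac13,T]$. By the holomorphic implicit function theorem, $\Theta$ is holomorphic and bounded by $\Lambda^C$ on a ball of radius $\Lambda^{-C}$. Using stability, and $\rho e=1-\rho$ once more,
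\begin{align*}
\phi^-&=\Theta(y+\theta^2A^-,z)+\tO(\theta^4),\\
\phi^+&=\Theta(y+\theta^2A^++\theta^3,z)-\theta^3+\tO(\theta^4).
\end{align*}
We define the mirror at this junction by $\phi^+=\phi^-$. It passes through $V_{j_i}$, where it is tangent to $\{x=0\}$. Its normal is the difference of the unit vectors $\nabla\phi^+$ and $\nabla\phi^-$, so it reflects the incoming family exactly onto the outgoing one. By Taylor's formula, after division by $\theta^2\partial_\tau\Theta(y,z)$ its equation reads
\[
A^+-A^-=\theta\Big(\frac1{\partial_\tau\Theta(y,z)}-1\Big)+\tO(\theta^2).
\]
Now $\partial_\tau\Theta$ is the value of $\rho$ at the critical point, so $1/\partial_\tau\Theta-1=\frac12|H^{-1}z|^2+\cdots$. By stability the mirror is $\xi=F(y)+\theta a(y,z)$ with $a=\tO(1)$. Comparing quadratic terms,
\[
\nabla_z^2a(0)=\tfrac12H^{-2}+O(\Lambda^C\theta)\geq2\Lambda^{-3}.
\]
Hence this mirror is tame. The terms $\theta^3e$ were introduced only to obtain this convexity in $z$.

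\smallskip\noindent\emph{Step 4: curving the cylinders.}
With $\theta$ fixed, replace each cylinder by the tame mirror $\xi=2y^2+\delta|z|^2$, and keep all the $\phi^+$. By the theorem of Malus and Dupin, the family leaving each string is still normal to a hypersurface. For small $\delta>0$ it therefore has an eikonal $\phi^-_\delta$ near the next junction, equal to $\sigma$ at that point, whose $k$-jet tends to that of $\phi^-$ as $\delta\to0$. If $\delta$ is small enough, Step 3 applies to $\phi^-_\delta$ without change, and all mirrors are tame. By \eqref{ends}, the rays from $O_0$ close to $\gamma$ pass through $O_T$. By the first variation formula they all have length $T$.
\end{proof}

\subsection{Repeating the lens}
We recall the linearized flow along a broken ray. Choose an orthonormal frame of the normal space of the ray, constant on each chord and reflected in the tangent hyperplane at each vertex. In this frame a Jacobi field $\eta(t)\in\R^{d-1}$ is continuous, and affine on each chord. At a vertex, $\dot\eta$ jumps by $-R\eta$, where the symmetric matrix $R$ is defined by
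\begin{equation}\label{kick}
R\,\pi Y\cdot\pi Y=2\theta\,\mathrm{II}(Y,Y).
\end{equation}
Here $Y$ is any tangent vector, $\pi Y$ is its component normal to the ray, $\theta$ is the sine of the angle with the mirror, and $\mathrm{II}$ is the second fundamental form. The transfer matrix $\Phi(t):(\eta,\dot\eta)(0)\mapsto(\eta,\dot\eta)(t)$ is symplectic.

A broken ray of length $t_*\leq1$ is a \emph{$(K,\lambda)$-relay} if:
\begin{enumerate}
\item[(i)] the lengths of the chords that carry it, and the sines of their angles with the boundary at the reflection points, are at least $1/\lambda$;
\item[(ii)] $\|\Phi(t)\|\leq\lambda$ for $0\le t\le t_*$;
\item[(iii)] at times $0=s_0<\dots<s_K=t_*$ it is at the midpoint of a chord, and $\Phi(s_l)=\left(\begin{smallmatrix}I&0\\ *&I\end{smallmatrix}\right)$.
\end{enumerate}

Set $\ell=\theta^{1/k}$, $K=\lceil\ell^{-1/2}\rceil$ and $J=2KT$. The hyperplane orthogonal to $\gamma$ at any $O_j$ is a hyperplane of symmetry of $\gamma$. Reflect the lens of Proposition \ref{lens} successively in these hyperplanes at $O_T,O_{2T},\dots$. We obtain tame mirrors at $V_1,\dots,V_J$. The matrices $R$ are symmetric in time about each multiple of $T$, hence $2T$-periodic.

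A Jacobi field with $\eta(0)=0$ vanishes at $T$, so it is odd about $T$. Thus $\eta(2T)=0$ and $\dot\eta(2T)=\dot\eta(0)$. Being symplectic, $\Phi(2T)$ is therefore of the form $\left(\begin{smallmatrix}I&0\\ S&I\end{smallmatrix}\right)$, and $\Phi(2lT)=\left(\begin{smallmatrix}I&0\\ lS&I\end{smallmatrix}\right)$. For a tame mirror, $\|\mathrm{II}\|\leq5\theta$ and $|\pi Y|\geq\theta|Y|$, so $\|R\|\leq10$. Consequently $\|\Phi(t)\|\leq C^T\leq\theta^{-C}$ for $t\leq2T$, and $\|\Phi(t)\|\leq K\theta^{-C}$ for $t\leq J$.

Given $|\kappa|\leq1/10$, move the configuration rigidly in the $(x,y)$ variables so that $V_1=0$ and the circle is tangent there to $\{x=\kappa y\}$ from above. Then shrink it by the factor $\ell$. The following lemma is also proved in the Appendix.

\begin{lemma}\label{glue}
There is a smooth function $g$ on $\{|Y|\leq1\}$, with $\nabla^2g>0$ and $\|g\|_{C^k}\leq\ell^{1/3}$, such that the graph $x=\kappa y+g(Y)$ passes through the images of $V_0,\dots,V_{J+1}$ and coincides with the images of the mirrors near those of $V_1,\dots,V_J$.
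\end{lemma}

Note that $(J+1)\ell\leq\ell^{1/3}$. By strict convexity the open chords lie above the graph. We have proved the following.

\begin{prop}\label{relay}
For every $k\geq3$ there are $\theta(k)>0$ and $C(k)\geq1$, with $C(k)$ nondecreasing, such that the following holds for $\theta\leq\theta(k)$, $\ell=\theta^{1/k}$ and $|\kappa|\leq1/10$. There is a smooth $g$ on the unit ball, with $\nabla^2g>0$ and $\|g\|_{C^k}\leq\ell^{1/3}$, such that the region $\{x\geq\kappa y+g(Y),\ |Y|\leq\ell^{1/3}\}$ contains a $(K,\theta^{-C(k)})$-relay of length at most $\ell^{1/3}$, with $K\geq\ell^{-1/2}$. All rays issued from its initial point in nearby directions meet again at one interior point, at one time $t\in(0,\ell^{1/3}]$.
\end{prop}

\subsection{The domain}\label{domain}
Let $\theta_n=e^{-n^2}$. Let $k_n\to\infty$ be any nondecreasing sequence of integers such that $\theta_n\leq\theta(k_n)$ and $6k_n\leq n$ for large $n$. Then $\ell_n=\theta_n^{1/k_n}$ satisfies $\ell_n^{1/3}\leq e^{-2n}$. Only large $n$ are considered below. Fix a smooth convex function $\mathsf m$ with $\mathsf m(t)=2$ for $t\leq1$ and $\mathsf m(t)=t$ for $t\geq3$.

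The function $f_*(Y)=e^{-1/|Y|}$ has positive definite Hessian for $0<|Y|<1/3$. Let $\mathcal B_n$ be the ball of center $Y_n=(1/n,0)$ and radius $n^{-3}$. These balls are disjoint, and on $\mathcal B_n$ we have $\nabla^2f_*\geq e^{-n}$ and $|\nabla^if_*|\leq C_in^{2i}e^{-n}$. Let $l_n$ be the affine function tangent to $f_*$ at $Y_n$; it depends only on $y$. Let $g_n$ be given by Proposition \ref{relay} for $k_n$, $\theta_n$ and the slope of $l_n$. Take $\chi_n\in C_0^\infty(\mathcal B_n)$, equal to $1$ on the concentric ball $\frac12\mathcal B_n$, with $|\nabla^i\chi_n|\leq C_in^{3i}$. With $\mu_n=n^{-7}e^{-n}$, define
\[
f=l_n+\mu_n\,\mathsf m\Big(\frac{f_*-l_n}{\mu_n}\Big)+\chi_n\,g_n(\cdot-Y_n)\ \text{ on }\mathcal B_n,\qquad f=f_*\ \text{ elsewhere}.
\]

On $\frac12\mathcal B_n$, $f$ is the sum of a convex function and of $g_n(\cdot-Y_n)$, so $\nabla^2f>0$. On the rest of $\mathcal B_n$ we have $f_*-l_n\geq n^{-6}e^{-n}/8>3\mu_n$. There $f=f_*+\chi_ng_n(\cdot-Y_n)$, and $\nabla^2f\geq e^{-n}-Cn^6e^{-2n}>0$. For $i\leq k_n$ we have $|\nabla^if|\leq C_in^{C_i}e^{-n}$ on $\mathcal B_n$. Hence $f$ is $C^\infty$, flat at $0$, and has positive definite Hessian away from $0$. Finally, $f=l_n+2\mu_n+g_n(\cdot-Y_n)$ for $|Y-Y_n|\leq e^{-2n}$, so $\{x\geq f\}$ contains a translate of the $n$-th relay.

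To close the surface, intersect $\{x>f\}$ with a ball and round the edge. Explicitly, set $\rho_1=f(Y)-x$, $\rho_2=|X|^2-1/25$ and, for a small $\varepsilon>0$,
\begin{equation}\label{close}
\Omega=\Big\{|X|<\tfrac14:\ \rho_2+\varepsilon\,\mathsf m\Big(2+\frac{\rho_1-\rho_2}\varepsilon\Big)-2\varepsilon<0\Big\}.
\end{equation}
The defining function is convex, is at least $\max(\rho_1,\rho_2)$, and equals $\rho_1$ near $0$. Its Hessian is positive definite where $\mathsf m'<1$, and it has the same $2$-jet as $\rho_1$ where $\mathsf m'=1$. So $\Omega$ is smooth, bounded and convex, and its second fundamental form is positive definite except at $0$.

\section{Counterexamples}\label{S3}

\subsection{The Green function at a focus}\label{green}
Consider a broken ray of length $t$ between interior points $P$ and $Q$, with finitely many reflections, all transversal, and with final direction $\xi_0$. We use the classical parametrix for transversal reflections \cite{Ch,GM} in the following form. Let $B$ be a classical pseudodifferential operator of order $0$, with kernel compactly supported in $\Omega\times\Omega$, microsupported close to $(Q,\xi_0)$ and elliptic at that point. Then $Be^{-it\sqrt{-\Delta}}$ is, modulo a smoothing operator, a classical Fourier integral operator of order $0$ associated with the billiard flow at time $t$, and it is elliptic along the given ray.

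Thus $\mathcal G=Be^{-it\sqrt{-\Delta}}\delta_P$ is a Lagrangian distribution of the same order as $\delta_P$. Its Lagrangian $\mathcal C$ is the image of a cone of $T_P^*\Omega$ under the flow. Let $\tau\varphi(X,Z)$, with $\tau>0$ and $Z\in\R^{d-1}$, be any nondegenerate phase parametrizing $\mathcal C$, such that $(X,Z)=(Q,0)$ is a critical point at which $\nabla_X\varphi=\xi_0$. By \cite[\S25.1]{Ho}, modulo a smooth function $\mathcal G=\int e^{i\tau\varphi}a\,\tau^{d-1}dZ\,d\tau$, where $a$ is a classical symbol of order $0$ supported near $Z=0$, whose principal part satisfies $a_0(Q,0)\neq0$.

Let $\varrho\geq0$ be a bump function supported near $\xi_0$, with $\varrho(\xi_0)=1$. The operators $\varrho(hD)B$ are uniformly bounded on $L^\infty$. By finite speed of propagation, $\chi(h\sqrt{-\Delta})$ agrees in the interior with $\chi(h|D|)$ up to a smoothing $O(h^\infty)$ error, so $\varrho(hD)BU_h(t)\delta_P=\varrho(hD)\mathcal G+O(h^\infty)$. Evaluating at $Q$ gives, with constants depending on the ray,
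\begin{equation}\label{low}
h^d\|U_h(t)\|_{L^1\to L^\infty}\gtrsim\Big|\int e^{i\tau\varphi(Q,Z)/h}a_h(Z,\tau)\,dZ\,d\tau\Big|-O(h^\infty).
\end{equation}
Here $a_h$ has fixed compact support, and $a_h=a_0(Q,Z)\tau^{d-1}\varrho(\tau\nabla_X\varphi(Q,Z))+O(h)$ in $C^\infty$.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\Omega$ be the domain \eqref{close}, and let $t_n\leq e^{-2n}$ be the focusing time of the $n$-th relay given by Proposition \ref{relay}. Then $\mathcal C$ is an open cone in $T_Q^*\Omega$. We may take $\varphi=(X-Q)\cdot\nu(Z)$, where $\nu$ parametrizes the unit sphere near $\xi_0$. Now $\varphi(Q,\cdot)=0$. If the support of $\varrho$ is small, the integral in \eqref{low} has a nonzero limit as $h\to0$.
\end{proof}

\subsection{Setup for the beams}
Theorem \ref{T2} requires a quantitative statement.

\begin{prop}\label{beams}
There is $C_*=C_*(d)\geq1$ with the following property. Let $\Omega$ be smooth, bounded and convex, and let it contain a $(K,\lambda)$-relay of length $t_*$, with $\lambda$ large in terms of $\Omega$ and $\chi$. Then, for all sharp admissible pairs and all $h\leq\lambda^{-C_*}$,
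\[
S_{q,r}(h,t_*)\geq cK^{1/q},\qquad c=c(\Omega,\chi)>0.
\]
\end{prop}

The proof ends in Section \ref{norms}. In it, the exponents $C$ in $\lambda^C$ depend only on $d$, while multiplicative constants may depend on $\Omega$ and $\chi$. Taking $C_*$ large makes every error $O(\lambda^Ch^{1/2})$ as small as we wish. A function is \emph{negligible} if it is uniformly $O(\lambda^Ch^d)$.

There are at most $\lambda+1$ chords. To the $j$-th one, $j\geq0$, we attach Euclidean coordinates $(\sigma,\eta)\in\R\times\R^{d-1}$ on $\R^d$. Here $\sigma$ extends the time along the ray, and $\eta$ refers to the normal frame. If $V,V'$ are the endpoints of the chord, then
\begin{equation}\label{geo}
\min(|X-V|,|X-V'|)\leq\lambda^C|\eta|\qquad\text{for }X\in\partial\Omega.
\end{equation}
Indeed, by (i) and the interior ball condition, some point $O$ of the chord is at distance $\gtrsim\lambda^{-2}$ from $\partial\Omega$. The gauge of $\Omega$ centered at $O$ is then $O(\lambda^2)$-Lipschitz. It equals $1$ at $X$, hence $1+O(\lambda^2|\eta|)$ at the projection of $X$ on the line $VV'$. This gives \eqref{geo}.

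Let $\mathcal J(t)$ be the matrix Jacobi field with $\mathcal J(0)=I$ and $\dot{\mathcal J}(0)=i\lambda I$. Let $\mathcal J_j(\sigma)$ be the affine extension of its restriction to the $j$-th chord. Conservation of the symplectic form gives $\mathcal J_j^T\dot{\mathcal J}_j=\dot{\mathcal J}_j^T\mathcal J_j$ and $\mathcal J_j^*\dot{\mathcal J}_j-\dot{\mathcal J}_j^*\mathcal J_j=2i\lambda I$. So $\mathcal J_j$ is invertible, $\|\mathcal J_j^{-1}\|\leq\|\dot{\mathcal J}_j\|/\lambda$, and $M_j=\dot{\mathcal J}_j\mathcal J_j^{-1}$ is symmetric with $\im M_j=\lambda(\mathcal J_j\mathcal J_j^*)^{-1}$. Set
\[
\phi_j=\sigma+\tfrac12M_j(\sigma)\eta\cdot\eta,\qquad a_j=(-1)^j\lambda^{\frac{d-1}4}\big(\det\mathcal J_j(\sigma)\big)^{-1/2},
\]
with the square root continuous along the ray. By (ii), $M_j$, $(\im M_j)^{-1}$, $a_j$ and their first two derivatives are $O(\lambda^C)$ on $\overline\Omega$. Our approximate solution is
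\[
v=\sum_jv_j,\qquad v_j(t,X)=h^{-\frac{d+1}4}a_j\int e^{i\tau(\phi_j-t)/h}\psi(\tau)\,d\tau ,
\]
where $\psi\in C_0^\infty((1-\varepsilon,1+\varepsilon))$ will be fixed below in terms of $d$ and $\chi$ only.

The function $\Psi(w)=\int e^{i\tau w}\psi\,d\tau$ and its derivatives decay rapidly in $\{\im w\geq0\}$. Moreover $|\phi_j-t|\geq\lambda^{-C}(|\sigma-t|+|\eta|^2)$. Thus $\|v_j(t)\|_{L^2(\Omega)}\leq\lambda^C$, and each additional factor $|\eta|$ gains $h^{1/2}$ in this bound. Also, $v_j$ and $h\partial_tv_j$ are negligible where $|\sigma-t|+|\eta|\geq\lambda^{-C}$.

\begin{lemma}\label{errors}
For $0\le t\le t_*$ we have $\|(\partial_t^2-\Delta)v_j(t)\|_{L^2(\Omega)}\leq\lambda^C$. Moreover, $\|v\|_{L^2([0,t_*]\times\partial\Omega)}\leq\lambda^Ch^{1/2}$.
\end{lemma}

\begin{proof}
We have
\[
h^{\frac{d+1}4}(\partial_t^2-\Delta)v_j=\frac{1-\nabla\phi_j\cdot\nabla\phi_j}{h^2}a_j\Psi''-\frac{2\nabla\phi_j\cdot\nabla a_j+a_j\Delta\phi_j}h\Psi'-(\Delta a_j)\Psi .
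\]
Since $\dot M_j=-M_j^2$ and $2\dot a_j=-a_j\operatorname{tr}M_j$, the two numerators are $O(\lambda^C|\eta|^4)$ and $O(\lambda^C|\eta|^2)$. This proves the first bound.

By \eqref{geo}, $v_j|_{\partial\Omega}$ is negligible outside the balls of radius $1/(4\lambda)$ about the endpoints of its chord. The first endpoint of the first chord and the last endpoint of the last chord contribute negligibly, since $|\sigma-t|\geq1/(4\lambda)$ in their balls. The other contributions come in pairs $v_{j-1}+v_j$, near a reflection point $V$. Write $X-V=Y+xn$, with $Y$ tangent and $n$ the inner normal. On $\partial\Omega$ we have $2x=\mathrm{II}(Y,Y)+O(|Y|^3)$. Since $M_j-M_{j-1}=-R$ at $V$, \eqref{kick} gives
\[
\phi_j-\phi_{j-1}=2\theta x-\tfrac12R\,\pi Y\cdot\pi Y+O(\lambda^C|Y|^3)=O(\lambda^C|Y|^3).
\]
Also $a_j+a_{j-1}=O(\lambda^C|Y|)$, and by \eqref{geo} both phases have imaginary part at least $\lambda^{-C}|Y|^2$. Plancherel's formula in $t$ yields
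\[
\int_\R|v_{j-1}+v_j|^2dt\leq\lambda^Ch^{-\frac{d-1}2}\big(|Y|+|Y|^3/h\big)^2e^{-\lambda^{-C}|Y|^2/h}.
\]
The integral of the right-hand side over $Y\in\R^{d-1}$ is $O(\lambda^Ch)$.
\end{proof}

Let $I_l=[s_l,s_l+1/(4\lambda)]$ for $0\leq l<K$; these intervals are disjoint. Suppose that $t\in I_l$ and that the ray is on the $j$-th chord at that time. Then $t$ is at distance at least $1/(4\lambda)$ from all reflection times. By (i) and convexity, the center $(\sigma,\eta)=(t,0)$ of any other beam is at distance at least $1/(4\lambda^2)$ from $\Omega$, so the other beams are negligible.

By (ii) and (iii), $\|\mathcal J_j(\sigma)-I\|\leq2/3$ for $|\sigma-s_l|\leq1/(3\lambda)$. For these $\sigma$ we get $\|M_j\|\leq6\lambda$, $\im M_j\geq\lambda/3$ and $|a_j|\lesssim\lambda^{(d-1)/4}$; for the other $\sigma$, $v_j$ is negligible. With $\mathcal V=h(h/\lambda)^{(d-1)/2}$ we find, up to negligible terms,
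\[
|v|+|h\partial_tv|\lesssim\mathcal V^{-1/2}\big(1+(|\sigma-t|+\lambda|\eta|^2)/h\big)^{-2d}.
\]
By \eqref{adm}, it follows that
\begin{equation}\label{dual}
\|v(t)\|_{L^{r'}}+\|h\partial_tv(t)\|_{L^{r'}}\lesssim\mathcal V^{\frac12-\frac1r}=h^\beta\lambda^{-1/q},\qquad t\in I_l.
\end{equation}

\subsection{Choosing the initial data}
Write $v_0^\psi$ for the first beam at $t=0$, to display its dependence on $\psi$. Freezing $M_0$ and $a_0$ at $\sigma=0$ changes it by $O(\lambda^Ch)$ in $L^2$. By \eqref{geo}, the initial point of the ray is at distance at least $\lambda^{-C}$ from $\partial\Omega$. Plancherel's formula in $\sigma$ therefore gives
\begin{equation}\label{norm}
\|v_0^\psi\|_{L^2(\Omega)}^2=2\pi^{\frac{d+1}2}\int|\psi(\tau)|^2\tau^{-\frac{d-1}2}d\tau+O(\lambda^Ch).
\end{equation}
Normalize $\psi$ so that the main term is $1$. Let $u_0\in C_0^\infty(\Omega)$ be $v_0^\psi$ multiplied by a cut-off at scale $\lambda^{-C}$ about the initial point. Set $\mathcal D=h\sqrt{-\Delta}$ and $u(t)=U_h(t)u_0$.

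Up to $O(\lambda^Ch)$ in $L^2$, we have $v(0)=u_0$, $ih\partial_tv(0)=v_0^{\tau\psi}$ and, by Lemma \ref{errors}, $\mathcal D^2u_0=v_0^{\tau^2\psi}$. Applying \eqref{norm} to $(\tau-1)\psi$ and $(\tau^2-1)\psi$ gives
\[
\|ih\partial_tv(0)-u_0\|_{L^2}\leq2\varepsilon,\qquad\|(\mathcal D-1)u_0\|_{L^2}\leq\|(\mathcal D^2-1)u_0\|_{L^2}\leq3\varepsilon .
\]
By the spectral theorem, $u(0)=\chi(\mathcal D)u_0$ and $ih\partial_tu(0)=\mathcal D\chi(\mathcal D)u_0$ are within $C_\chi\varepsilon$ of $u_0$. Consider
\[
\Pi(t)=\int_\Omega(ih\partial_tu)\,\overline v+u\,\overline{ih\partial_tv}.
\]
We fix $\varepsilon$ so small that $|\Pi(0)|\geq3/2$.

\subsection{Strichartz norms. Choice of $k_n$}\label{norms}
Rellich's identity gives the trace bound $\|\partial_nu\|_{L^2([0,1]\times\partial\Omega)}\lesssim\|\nabla_{t,X}u(0)\|_{L^2}\lesssim1/h$; see \cite{LLT}. By Green's formula and Lemma \ref{errors}, for $0\le t\leq t_*$,
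\[
|\Pi(t)-\Pi(0)|\leq h\int_0^t\!\!\int_{\partial\Omega}|\partial_nu||v|+h\int_0^t\!\!\int_\Omega|u|\,|(\partial_t^2-\Delta)v|\leq\lambda^Ch^{1/2}.
\]
So $|\Pi(t)|\geq1$. H\"older's inequality and \eqref{dual} now give
\[
h^\beta\big(\|U_h(t)u_0\|_{L^r}+\|U_h(t)\mathcal Du_0\|_{L^r}\big)\gtrsim\lambda^{1/q},\qquad t\in\textstyle\bigcup_lI_l .
\]
This set of times has measure $K/(4\lambda)$, and $\|u_0\|_{L^2}+\|\mathcal Du_0\|_{L^2}\leq3$. Taking the $L^q$ norm proves Proposition \ref{beams}.\qed

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\epsilon_n=\sup_{h\leq\theta_n}\log\omega(h)/\log(1/h)$, which tends to $0$. In Section \ref{domain}, let $k_n$ grow so slowly that $\epsilon_nk_{n+1}C(k_{n+1})\to0$. The domain contains a $(K_n,\lambda_n)$-relay of length at most $e^{-2n}$, with $\log K_n\geq n^2/(2k_n)$ and $\log\lambda_n=C(k_n)n^2$. The numbers $h_n=\lambda_n^{-C_*}\leq\theta_n$ decrease to $0$. For large $n$ and $h_{n+1}<h\leq h_n$, Proposition \ref{beams} gives $S_{q,r}(h,t_0)\geq cK_n^{1/q}$, while
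\[
\log\omega(h)\leq\epsilon_nC_*C(k_{n+1})(n+1)^2=o(\log K_n).
\]
Since $K_n\to\infty$, the theorem follows.
\end{proof}

\subsection{Domains of finite type}
We now prove Theorem \ref{T3}, for which a single reflection is enough. Suppose that, in orthonormal coordinates centered at $V\in\partial\Omega$, the domain is locally $\{x>a\epsilon F(y/a,z/a)\}$. Here $a$ and $\epsilon$ are small, and $F$ is analytic, even in $y$, with $F(0)=0$ and $dF(0)=0$. Let $P,Q=(a\epsilon b,\mp ac,0)$, with $c>0$ and $b>F(c,0)$. The length of the path from $P$ to $Q$ through the boundary point above $(ay,az)$ is
\[
a\sum_\pm\big((c\pm y)^2+|z|^2+\epsilon^2(b-F(y,z))^2\big)^{1/2}.
\]
It has a nondegenerate minimum in $z$, at a point $z=O(y^2)$. The minimum value is $a(2c+\epsilon^2\mathcal R(y))$, where $\mathcal R$ is even and analytic, depends analytically on the parameters, and satisfies
\begin{equation}\label{R}
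\mathcal R(y)=\frac{c\,(b-F(y,0))^2}{c^2-y^2}+O(\epsilon^2).
\end{equation}

Suppose that $\mathcal R(y)-\mathcal R(0)=O(y^{2k+2})$. Apply \eqref{low} to the ray $PVQ$, of length $t=O(a)$, with $\varphi(X,Z)=|X-Z|+|Z-P|-t$ and $Z\in\partial\Omega$. By the splitting lemma, in suitable coordinates $\varphi(Q,\cdot)$ is either $|z|^2$ or $|z|^2\pm y^{2k'+2}$ with $k'\geq k$. Stationary phase has a nonzero leading term in each case, so that
\[
h^d\|U_h(t)\|_{L^1\to L^\infty}\gtrsim h^{\frac{d-2}2+\frac1{2k+2}}\qquad(h\to0).
\]
It remains to arrange this order of vanishing for arbitrarily small $a$.

\smallskip
(a) Near $X_1=-1$ the boundary is $1+X_1=\frac14(X_2^4+\dots+X_d^4)$, up to terms of order $8$. Let $V$ lie above $(X_2,\dots,X_d)=(a,a,0,\dots,0)$, and take $y=(X_2-X_3)/\sqrt2$ and $\epsilon=a^3$. Then $F$ is even in $y$ and analytic in $a$, and for $a=0$ we have $F(y,0)=\frac32y^2+\frac18y^4$. For $a=0$, \eqref{R} reads
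\[
\mathcal R=\frac{b^2}c+\frac c{c^2-y^2}\Big[\Big(\frac{b^2}{c^2}-3b\Big)y^2+\frac{9-b}4y^4+O(y^6)\Big].
\]
The coefficients of $y^2$ and $y^4$ vanish at $(b,c)=(9,\sqrt3)$, with nonzero Jacobian in $(b,c)$. Moreover $F(\sqrt3,0)=45/8<9$. The implicit function theorem gives, for every small $a$, a pair $(b,c)$ with $\mathcal R-\mathcal R(0)=O(y^6)$.

\smallskip
(b) Write $1-\sqrt{1-y^2}=\sum_{j\geq1}c_jy^{2j}$; all $c_j$ are positive and their sum is $1$. We look for the boundary in the form
\[
x=f(y,z)=C_0|z|^{2k}+\sum_{j=1}^kC_j(|z|^2)\,|z|^{2k-2j}y^{2j},
\]
with $C_0$ a large constant and $C_j$ analytic, $C_j(0)=c_j$. The leading homogeneous part of $f$ has $\partial_y^2>0$ away from $0$. Its Hessian is positive definite on $\{z=0,\ y\neq0\}$, hence everywhere away from $0$ if $C_0$ is large. So $\nabla^2f>0$ in a punctured neighborhood of $0$, and the graph can be closed as in \eqref{close}, with a smaller ball. The resulting domain has the required type.

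Let $V$ lie above $y=0$, $z=(a,0,\dots,0)$, and take $\epsilon=a^{2k-1}$ and $b=c=1$. The $j$-th term of the sum moves the boundary by $O(y^{2j})$, and the minimum in $z$ is attained at distance $O(y^2)$ from the $y$-axis through $V$. So the coefficient of $y^{2j}$ in $\mathcal R$ has the form $A(a)C_j(a^2)+A_j(a)$, where $A(0)=-2$ and $A_j$ depends only on $C_0,\dots,C_{j-1}$. Both $A$ and $A_j$ are analytic, and they are even by the symmetry $z\mapsto-z$. Define $C_j(a^2)=-A_j(a)/A(a)$ successively for $j=1,\dots,k$. Then $\mathcal R-\mathcal R(0)=O(y^{2k+2})$ for all small $a$. At $a=0$ this says that $(1-F(y,0))^2=1-y^2+O(y^{2k+2})$. Hence $C_j(0)=c_j$ as required, and $F(1,0)=c_1+\dots+c_k<1=b$. This completes the proof of Theorem \ref{T3}.\qed

\appendix
\section{Complements on strings of mirrors}

\subsection{Proof of Lemma \ref{string}}
Let the ray cross the successive transversals at $O_{j+i}(s_i)$, with $s_0=s$ and $s_N=s'$. Rays correspond to critical points of $\sum_{i=1}^NG(s_{i-1},s_i)$ with respect to $s_1,\dots,s_{N-1}$, that is, to solutions of
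\[
\partial_2G(s_{i-1},s_i)+\partial_1G(s_i,s_{i+1})=0,\qquad0<i<N.
\]
By \eqref{G}, the linear part of this equation for $\theta=0$ is $6s_i=s_{i-1}+s_{i+1}$. On a small fixed complex polydisk it is therefore equivalent to $s_i=\Gamma(s_{i-1},s_{i+1})$, where $\Gamma(0)=0$ and $|\partial_1\Gamma|,|\partial_2\Gamma|\leq1/5$. The contraction principle in the supremum norm gives a unique solution. It is holomorphic in $(s,s')$ on a fixed bidisk, and real for real data.

Let $\mu=\max_i2^{N-i}|\partial_{s'}s_i|\geq1$. For $0<i<N$, the differentiated equation gives $2^{N-i}|\partial_{s'}s_i|\leq\frac15(\frac\mu2+2\mu)=\frac\mu2$. So the maximum is attained at $i=N$, and $|\partial_{s'}s_i|\leq2^{i-N}$. In the same way $|\partial_ss_i|\leq2^{-i}$.

The critical value $G_N(s,s')$ is symmetric, vanishes at $0$ together with its differential, and satisfies $\partial_sG_N=\partial_1G(s,s_1)$. Set $b(s)=G_N(s,0)$. Then $|b|\leq C$, and $b''(0)=\partial_1^2G(0)+\partial_1\partial_2G(0)\,\partial_ss_1\in[2,4]$. Next,
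\[
\partial_s\partial_{s'}G_N=\partial_1\partial_2G(s,s_1)\,\partial_{s'}s_1=O(2^{-N}).
\]
Integrating in $s$ and $s'$ gives the bound on $\epsilon=G_N-b(s)-b(s')$. Finally, at the origin the numbers $\partial_{s'}s_i$ solve a three-term recurrence whose outer coefficients equal $\partial_1\partial_2G(0)\neq0$. Since $\partial_{s'}s_0=0$ and $\partial_{s'}s_N=1$, we have $\partial_{s'}s_1\neq0$.\qed

\subsection{Proof of Lemma \ref{glue}}
We work after the rigid motion and before the shrinking, on $\{|Y|\leq1/\ell\}$. Since $\theta/\ell\to0$, the circle is a graph $x=\kappa y+\theta F_\circ(y)$ there, with $1\leq F_\circ''\leq3$ and bounded higher derivatives. The $y$-coordinates $y_j$ of the vertices are at least $1/2$ apart.

The frame at $V_j$ is rotated by an angle $|\vartheta|\leq1/9$ with respect to the fixed frame. Rewriting a graph in the fixed frame multiplies its second derivative in $y$ at $V_j$ by $\cos^{-3}\vartheta$, and its Hessian in $z$ by $\cos^{-1}\vartheta$. By the stability property of Section \ref{jets}, the $j$-th mirror is thus
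\[
x=\kappa y+\theta\big(F_\circ(y)+f_j(y-y_j)+\delta_ja_j(y-y_j,z)\big),
\]
where $0<\delta_j\leq\theta$, the germs $f_j,a_j$ are $\tO(1)$ and vanish at $0$ with their differentials, and
\[
\tfrac12\leq F_\circ''(y_j)+f_j''(0)\leq5,\qquad\nabla_z^2a_j(0)\geq\Lambda^{-3}.
\]

Write each germ as its Taylor polynomial of degree $k$ plus a remainder, and cut off the remainder at a small enough scale. This gives smooth representatives of the same germs with $C^k$ norm at most $\Lambda^C$ on the unit ball. Since $k\geq3$, there is $r_0=\Lambda^{-C}$ such that $\frac13\leq F_\circ''(y_j+y)+f_j''(y)\leq6$ and $\nabla_z^2a_j\geq\Lambda^{-3}/2$ for $|y|,|z|\leq2r_0$. Let $0\leq\chi_0\leq1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $\chi_j(y)=\chi_0((y-y_j)/r_0)$ for $1\le j\le J$.

On each side of $y_j$, the moments of order $0$ and $1$ of $\chi_jf_j''(\cdot-y_j)$ about $y_j$ are $O(r_0)$. Cancel them by adding a function supported in $\{\frac1{10}\leq|y-y_j|\leq\frac15\}$, of size $O(r_0)$ in $C^k$. Integrating twice from $y_j$ gives a function equal to $f_j(\cdot-y_j)$ near $y_j$ and supported in $\{|y-y_j|\leq\frac15\}$. Adding all these functions to $F_\circ$ yields a function $F_0$ with $F_0''\geq1/3$.

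With $\mathsf m$ as in Section \ref{domain}, let $F_1(z)=r_0^2(\mathsf m(3|z|^2/r_0^2)-2)$. This function is convex, vanishes near $0$, and has Hessian $6I$ for $|z|\geq r_0$. Set $\delta_*=\theta\min_j\delta_j$ and
\[
F=F_0(y)+F_1(z)+\delta_*|z|^2+\sum_{j=1}^J\chi_j(y)^2\chi_0\Big(\frac{|z|}{r_0}\Big)\big(\delta_ja_j(y-y_j,z)-\delta_*|z|^2\big).
\]
The graph $x=\kappa y+\theta F$ contains $V_0$, $V_{J+1}$ and the germs of all the mirrors. At each point at most one term of the sum is present, and
\[
\partial_y^2F\geq\tfrac14,\qquad|\partial_y\nabla_zF|\leq\Lambda^C\delta_j\chi_j,\qquad\nabla_z^2F\geq\delta_*+\tfrac13\Lambda^{-3}\delta_j\chi_j^2 .
\]
The last bound comes from $a_j$ when $|z|\leq r_0$ and from $F_1$ when $|z|\geq r_0$. Since $\delta_j\leq\theta$, the Schur complement of $\partial_y^2F$ is at least $\delta_*$, so $\nabla^2F>0$.

Finally $F(0)=0$, $dF(0)=0$, and the derivatives of $F$ of orders $2$ to $k$ are bounded by $\Lambda^C$. Hence $g(Y)=\ell\theta F(Y/\ell)$ satisfies $\|g\|_{C^k}\leq\Lambda^C\theta\ell^{1-k}=\Lambda^C\ell\leq\ell^{1/3}$.\qed

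\end{document}
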